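# Stochastic k-set packing: a (1−ε)-approximation with O(1/p) non-adaptive queries per element

Claude

*Autonomous unpublished manuscript*

**Abstract.** In stochastic $k$-set packing, each edge of a known hypergraph exists with probability at least $p$, and an edge must be queried before it can be used. We show that one round of $O_{k,\varepsilon}(1/p)$ queries per vertex recovers a $1-\varepsilon$ fraction of the omniscient optimum. This answers a question of Blum, Dickerson, Haghtalab, Procaccia, Sandholm and Sharma. For $k\ge3$, the best previous ratio was $2/k-\varepsilon$, even with adaptive queries. The dependence on $p$ is optimal. The theorem allows arbitrary weights and vertex failures, and so applies to kidney exchange with cycles and chains of any bounded length.

## 1. Introduction

### The model

Let $(V,E)$ be a finite hypergraph whose edges are nonempty and have at most $k$ vertices, where $k\ge 2$. Parallel edges are allowed. Edge $e$ has weight $w_e>0$. A *matching* is a set of pairwise disjoint edges.

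Each edge $e$ has a coin that succeeds with known probability $p_e\ge p>0$. Each vertex $v$ has a coin that succeeds with known probability $\rho_v\ge\rho>0$. The coins are independent, and $\omega$ denotes their outcome. An edge is *realized* if its own coin and the coins of all its vertices succeed. Standard stochastic $k$-set packing is the case $\rho=1$.

For $Q\subseteq E$, let $f_Q(\omega)$ be the maximum weight of a matching of realized edges of $Q$, and let
$$\operatorname{opt}(Q)=\mathbb E_\omega f_Q(\omega).$$
A non-adaptive algorithm chooses a query set $Q$ of small maximum degree without seeing $\omega$. Its approximation ratio is $\operatorname{opt}(Q)/\operatorname{opt}(E)$.

### Previous results

To our knowledge, the best results for $k\ge 3$ with a number of queries per vertex independent of the size of the instance are the following. All assume $\rho=1$.

| Reference | Adaptive ratio | Non-adaptive ratio | Weights |
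|---|---|---|---|
| Blum et al. [7] | $2/k-\varepsilon$ | $4/(k^2+2k)-\varepsilon$ | unit |
| Maehara–Yamaguchi [15] | $\frac{1-\varepsilon}{k-1+1/k}$ | $\frac{1-\varepsilon}{2(k-1+1/k)}$ | bounded integers |
| Dughmi–Kalayci–Patel [11] (average degree) | – | the correlation gap, $\Theta(1/k)$ | arbitrary |
| **This paper** | $1-\varepsilon$ | $1-\varepsilon$ | arbitrary |

The algorithms of [7] run in polynomial time. In kidney exchange, however, the scarce resource is medical tests. Blum et al. therefore left open whether an exponential-time algorithm can do better with $O(|V|)$ queries, and in particular whether it can reach $1-\varepsilon$.

More is known for graphs.

- For unit weights, Behnezhad, Derakhshan and Hajiaghayi [6] obtained $1-\varepsilon$. Behnezhad [4] recently reduced the degree to $\operatorname{poly}(1/\varepsilon)/p$.
- For arbitrary weights, $1-\varepsilon$ is known with degree superpolynomial in $1/p$ [5], and $0.68$ is known with degree $O(1/p)$ [10].
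- With vertex failures, Farhadi, Gilbert and Hajiaghayi [12] obtained constant ratios and asked for $1-\varepsilon$.

The $(1-\varepsilon)$ results for graphs rely on alternating paths, which are not available for $k\ge3$.

### New results

Write $W=\max_e w_e/\min_e w_e$.

**Theorem 1.** For every $k\ge2$ there is a constant $c=c(k)$ with the following property. For every instance and every $\varepsilon\in(0,1/2]$, there is $Q\subseteq E$ with $\operatorname{opt}(Q)\ge(1-\varepsilon)\operatorname{opt}(E)$ and maximum degree at most
$$\frac1p\left(\frac{\min\{W,\varepsilon^{-1/\varepsilon}\}}{\varepsilon\rho}\right)^{c}.$$
For fixed $k$, a random $Q$ with this degree bound and with $\mathbb E\operatorname{opt}(Q)\ge(1-\varepsilon)\operatorname{opt}(E)$ can be found in expected polynomial time, given an oracle for maximum-weight matching in subhypergraphs of $(V,E)$.

In the setting of Blum et al., $W=\rho=1$, so the degree is $\varepsilon^{-c(k)}/p$. For graphs the oracle runs in polynomial time. The theorem thus also gives an efficient $(1-\varepsilon)$-approximation of degree $O_\varepsilon(1/p)$ for weighted graphs, and answers the question of [12]. Our exponent $c(k)$ is large, and for unweighted graphs [4] has a much better dependence on $\varepsilon$.

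The factor $1/p$ is necessary for any constant ratio, even adaptively. Consider the complete $k$-uniform hypergraph on $n\to\infty$ vertices, with unit weights, $p_e=p$ and $\rho=1$. Its optimum is $(1-o(1))n/k$. With $\Delta$ queries per vertex, an algorithm finds at most $p\Delta n/k$ realized edges in expectation.

In kidney exchange, tests are performed on arcs, so different cycles fail in a correlated way. Theorem 1 covers this model too.

**Corollary 2.** Consider a directed graph whose vertices and arcs survive independently, each with probability at least $q$. Suppose we are given a list of exchanges, each a directed cycle or path on at most $k$ vertices with a positive weight. Testing $O_{k,\varepsilon,q}(1)$ arcs per vertex, non-adaptively, preserves a $1-\varepsilon$ fraction of the expected maximum weight of vertex-disjoint surviving exchanges. If the weight of an exchange is its number of transplants, $(1/(\varepsilon q))^{O_k(1)}$ tests per vertex suffice.

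*Proof.* Represent each exchange by the set of its vertices and its arcs, which has at most $2k$ elements. Two such sets are disjoint exactly when the exchanges are vertex-disjoint. Apply Theorem 1 with $p=1$ and $\rho=q$, and test all arcs of the exchanges in $Q$. Each exchange through a vertex uses at most two arcs at that vertex. ∎

### The method

Our Lemma 3 adapts, and our duality step resembles, the *$b$-matching lemma* of Assadi, Khanna and Li [2]. They show that a graph with a large stochastic optimum contains a large $b$-matching. If it did not, there would be a dual certificate, and comparing the edges it leaves uncovered in the graph and in its realization gives a contradiction. They also use edge colouring to split $b$-matchings into matchings.

We discard a constant fraction of the edges at very small cost.

1. Contract tightly linked vertices into *blocks*. On blocks, a fractional $b$-matching can be rounded and edge-coloured almost without loss.
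2. Simulate one realization and compute its optimal matching $M$. Try to replace part of $M$ using a $b$-matching inside a random sample of the edges.
3. If this fails, take the dual certificate. It leaves few edges uncovered in the realized sample, and hence few overall, yet it leaves many edges of $M$ uncovered. Keep a small *container* that holds many of these edges of $M$, and try again.
4. The containers come from a small family. The edges we keep therefore work almost as well for a fresh realization as for the simulated one.

Several ingredients have precedents. Union bounds over dual certificates appear in [1, 15]. Lemma 4 is an approximate version of the hypergraph container method [3, 17], and we prove it in full. Step 4 is a sample-compression argument; a related combination of small seeds and concentration is used for stochastic vertex cover in [9]. The reduction to bounded weights follows Gupta and Peng [13].

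## 2. Cited tools

We use linear programming duality and three published results.

**Edge colouring** (Molloy and Reed [16, Theorem 2], in the form stated in [18, Section 2]). Fix an integer $\ell\ge2$ and $\delta\in(0,1)$, and let $b$ be sufficiently large. Every $\ell$-uniform hypergraph with degrees at most $b$, in which every two vertices lie together in at most $b^\delta$ edges, can be partitioned into at most $b+b^{1-(1-\delta)/\ell}\ln^5b$ matchings.

**Janson's inequality** ([14, Theorem 2.14]). Choose a random subset of a finite set by including elements independently. Let $Y_i$ indicate that it contains a fixed nonempty set $A_i$. Put $\mu=\sum_i\mathbb EY_i$ and $\bar\Delta=\sum_{A_i\cap A_j\neq\emptyset}\mathbb E[Y_iY_j]$, where the sum is over ordered pairs and includes $i=j$. Then
$$\Pr\Big[\sum_iY_i\le\mu/2\Big]\le\exp\big(-\mu^2/(8\bar\Delta)\big).$$

**Weakly self-bounding functions** (Boucheron, Lugosi and Massart [8, Theorem 1]). Let $Z\ge0$ be a function of independent variables. For each $i$, let $Z_i\le Z$ be a function that does not depend on the $i$-th variable. If $\sum_i(Z-Z_i)^2\le uZ$, then for $0\le\theta<2/u$,
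$$\ln\mathbb E\exp\big(\theta(Z-\mathbb EZ)\big)\le\frac{u\theta^2\,\mathbb EZ}{2-u\theta}.$$

## 3. Three lemmas

Let $\nu=\nu(\omega)$ be the maximum *cardinality* of a realized matching, and write $x_+=\max\{x,0\}$. The first lemma is a constant-factor analogue of the $b$-matching lemma. It fixes the scale of the instance.

**Lemma 3.** Let $S\subseteq E$ be inclusion-maximal subject to $\sum_{e\in S:\,v\in e}p_e\le2$ for every vertex $v$. Put $\lambda=\sum_{e\in S}p_e$. Then
$$\frac{\rho^k\lambda}{8k}\le\mathbb E\nu\le(k+1)\lambda,\qquad \mathbb E\nu^2\le(k+1)^2\lambda^2+\lambda .$$
If $\lambda\le1$, then $S=E$.

*Proof.* Call the sum at $v$ its *load*. Every edge outside $S$ contains a vertex of load greater than $1$. There are at most $k\lambda$ such vertices, and there are none if $\lambda\le1$. Hence $\nu\le k\lambda+Z$, where $Z$ counts the edges of $S$ whose own coin succeeds. Since $\mathbb EZ=\lambda$ and $\operatorname{Var}Z\le\lambda$, both upper bounds follow.

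For the lower bound, mark each edge of $S$ whose own coin succeeds independently with probability $1/(4k)$. An edge $e\in S$ is marked, realized and disjoint from all other marked edges with probability at least
$$\frac{p_e}{4k}\,\rho^k\Big(1-\frac{2k}{4k}\Big)=\frac{\rho^kp_e}{8k}.$$
Such edges form a matching. ∎

**Lemma 4 (approximate containers).** Let $0<\gamma\le1/3$, $0<\zeta\le1$ and $n,h>0$. Let $\mathcal F$ be a hypergraph with at most $h$ edges on a vertex set $X=X_1\sqcup\dots\sqcup X_k$ of size at most $n$. Parallel and empty edges are allowed. Suppose that

- every edge meets each $X_i$ in at most one vertex, and
- every two distinct vertices lie together in at most $\frac{\gamma^{k+2}}{9k}\cdot\frac hn$ edges.

Let $\phi(I)$ be the number of edges contained in $I\subseteq X$. Then there is a nonempty family $\mathcal J$ of subsets of $X$, with $\ln|\mathcal J|\le4k\sqrt\gamma\,n$, such that every $I$ with $\phi(I)\le\gamma h$ has a $J\in\mathcal J$ satisfying
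$$|I\setminus J|\le k\zeta n,\qquad \phi(J)\le(4/\zeta)^k\gamma h .$$

*Proof.* Put $h_i=(4/\zeta)^i\gamma h$ and $t_i=2h_{i-1}/(\zeta n)$. For $x\in X_i$ and $T\subseteq X\setminus X_i$, define
$$\psi_T(x)=\sum_{A\in\mathcal F:\ x\in A,\ A\setminus\{x\}\subseteq T}\gamma^{-(|A|-1)},\qquad J_i(T)=\{x\in X_i:\psi_T(x)\le t_i\}.$$
Let $\mathcal J$ consist of all sets $J_1(T_1)\cup\dots\cup J_k(T_k)$ with $|T_i|\le3\gamma n$ for every $i$. With $\theta=3\gamma$, the number of choices for each $T_i$ is at most
$$\theta^{-\theta n}(1+\theta)^n\le\exp\big(\theta(1-\ln\theta)n\big)\le\exp(2\sqrt\theta\,n)\le\exp(4\sqrt\gamma\,n).$$
This gives the bound on $|\mathcal J|$.

Given $I$, set $I_0=I$. For $i=1,\dots,k$ we will choose $T_i$ and set $I_i=(I_{i-1}\setminus X_i)\cup J_i(T_i)$, maintaining $\phi(I_i)\le h_i$.

For $x\in X_i$, let $\psi(x)$ count the edges $A\ni x$ with $A\setminus\{x\}\subseteq I_{i-1}$. Form $T$ by sampling each element of $I_{i-1}\setminus X_i$ independently with probability $\gamma$. Then $\mathbb E\psi_T(x)=\psi(x)$. The contributions of two edges to $\psi_T(x)$ are independent unless the edges share a vertex other than $x$, and their covariance is always at most $\gamma^{-k}$. Therefore
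$$\operatorname{Var}\psi_T(x)\le\gamma^{-k}\cdot\deg(x)\cdot k\cdot\frac{\gamma^{k+2}h}{9kn}=\frac{\gamma^2h\deg(x)}{9n}.$$
Since $\sum_{x\in X_i}\deg(x)\le h$, Cauchy–Schwarz gives $\mathbb E\sum_{x\in X_i}|\psi_T(x)-\psi(x)|\le\gamma h/3$. By Markov's inequality, with probability at least $1/3$ we have both
$$|T|\le3\gamma n\qquad\text{and}\qquad\sum_{x\in X_i}|\psi_T(x)-\psi(x)|\le\gamma h .$$
Take such a $T$ as $T_i$.

We have $I_{i-1}\cap X_i=I\cap X_i$, so
$$\sum_{x\in I\cap X_i}\psi_{T_i}(x)\le\phi(I_{i-1})+\gamma h\le2h_{i-1}.$$
Thus at most $2h_{i-1}/t_i=\zeta n$ elements of $I\cap X_i$ lie outside $J_i(T_i)$. Also,
$$\phi(I_i)\le\phi(I_{i-1})+\sum_{x\in J_i(T_i)}\psi(x)\le h_{i-1}+nt_i+\gamma h\le(2+2/\zeta)h_{i-1}\le h_i .$$
The set $J=I_k$ has the required properties. ∎

The proof finds $J$ from $I$ in expected polynomial time, without listing $\mathcal J$.

**Lemma 5 (selection from a small family).** Suppose all weights lie in $(0,1]$ and $\mathbb E\nu\le r$. Let $\mathcal Q$ be a fixed family of subsets of $E$. Let $Q\in\mathcal Q$ be chosen after seeing $\omega$, possibly using further randomness. Then for $0<\eta\le1/(k+1)$,
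$$\mathbb E\operatorname{opt}(Q)\ge\mathbb Ef_Q(\omega)-\frac{\ln|\mathcal Q|}{\eta}-(k+1)\eta r .$$

*Proof.* Fix $Q'\in\mathcal Q$ and let $Z=f_{Q'}(\omega)$. Let $Z_i\le Z$ be its value when coin $i$ is forced to fail. Fix a matching attaining $Z$. If $i$ is one of the at most $k+1$ coins of an edge $e$ of this matching, then $Z-Z_i\le w_e$. Otherwise $Z_i=Z$. Since weights are at most $1$, we get $\sum_i(Z-Z_i)^2\le(k+1)Z$.

As $\mathbb EZ\le r$, the self-bounding inequality gives $\ln\mathbb E\exp(\eta(Z-\mathbb EZ))\le(k+1)\eta^2r$. By Jensen's inequality,
$$\eta\,\mathbb E\max_{Q'\in\mathcal Q}\big(f_{Q'}-\operatorname{opt}(Q')\big)\le\ln\sum_{Q'\in\mathcal Q}\mathbb E\exp\big(\eta(f_{Q'}-\operatorname{opt}(Q'))\big)\le\ln|\mathcal Q|+(k+1)\eta^2r .$$
Dividing by $\eta$ proves the lemma. ∎

## 4. Discarding a constant fraction of the edges

**Proposition 6.** There are $a,\beta,\eta_0>0$, depending only on $k$, with the following property. Suppose all weights lie in $(0,1]$. Let $0<\eta\le\eta_0\rho^k$, let $r\ge\mathbb E\nu$ be a positive integer, and suppose $m=|E|\ge\eta^{-a}r/p$. Then there is a random $E'\subseteq E$ such that $|E'|\le(1-\beta)m$ always, and
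$$\mathbb E\operatorname{opt}(E')\ge\operatorname{opt}(E)-\mathbb E(\nu-r)_+-(2k+11)\eta r .$$

This section proves the proposition. Set
$$g=7k^2(k+6),\qquad a=g^{2k},\qquad\beta=\frac1{8k^{k+1}},\qquad D=\eta^{-a}.$$
We take $\eta_0$ sufficiently small in terms of $k$. In particular, every constant below that depends only on $k$ is at most $1/\eta$. Since $p$ is only a lower bound on the $p_e$, we may decrease it and assume
$$pm=Dr .$$

### Step 1. Blocks

For a set $S$ of vertices, define
$$d(S)=\frac rm\,|\{e\in E:S\subseteq e\}|.$$
Then $\sum_vd(v)\le kr$, so $V^+=\{v:d(v)>1/\eta\}$ has at most $k\eta r$ elements. Let $E_0$ be the set of edges avoiding $V^+$. Any matching has at most $k\eta r$ edges outside $E_0$. If $|E_0|\le m/2$, we output $E'=E_0$ and are done. Assume from now on that $|E_0|>m/2$.

For $t>0$, let $\Gamma_t$ be the graph on $\{v\notin V^+:d(v)\ge t\}$ in which $u$ and $v$ are adjacent when $d(\{u,v\})\ge t$. For $e\in E_0$:

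- the *$t$-blocks* of $e$ are the vertex sets of the components of the subgraph of $\Gamma_t$ induced on $e\cap V(\Gamma_t)$;
- the remaining vertices of $e$ are *$t$-loose*.

Consider twice the number of $t$-loose vertices of $e$ plus the number of its $t$-blocks. This quantity lies in $\{1,\dots,2k\}$. As $t$ decreases, it drops whenever the loose vertices or the blocks of $e$ change. Indeed, a vertex that stops being loose creates at most one block, and existing blocks can only merge.

Put $\tau_s=\eta^{g^s}$ for $0\le s\le2k$. Each $e\in E_0$ therefore has an index $s<2k$ for which its blocks and loose vertices are the same at $\tau_s$ and at $\tau_{s+1}$. Fix an $s$ that works for a set $F_0\subseteq E_0$ of at least $m/(4k)$ edges, and set
$$\tau=\tau_s,\qquad\gamma=\tau^{7k^2},\qquad\sigma=\tau_{s+1}=\gamma^{k+6}.$$
Note that
$$\tau\le\eta,\qquad\gamma\le\eta^{28},\qquad\sigma\le\gamma^8,\qquad\sigma D\ge1 .$$

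From now on, "block" and "loose" refer to the threshold $\tau$. A loose vertex has $d(v)<\tau$, so it lies in no block of any edge. Call a set $S$ of one or two vertices *thin* if $d(S)<\sigma$. A thin set lies in fewer than $\sigma m/r$ edges. The choice of $s$ gives:

> **(∗)** For $e\in F_0$, each loose vertex of $e$ is thin. Any two vertices in different blocks of $e$ form a thin pair.

Let $\mathcal B$ be the set of all blocks of edges of $F_0$. The graph $\Gamma_\tau$ has at most $kr/\tau$ vertices. Its degrees are at most $k/(\eta\tau)\le k\tau^{-2}$, because $\sum_{u\ne v}d(\{u,v\})\le k\,d(v)\le k/\eta$ for $v\notin V^+$. Counting connected sets of at most $k$ vertices gives
$$|\mathcal B|\le O_k\big(r\tau^{-(2k-1)}\big)\le\tau^{-2k}r .$$

Colour $\mathcal B$ uniformly at random with $k$ colours. The blocks of a given edge receive distinct colours with probability at least $k^{-k}$. So we can fix a colouring and a set $F\subseteq F_0$ with
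$$|F|\ge k^{-k}\cdot\frac m{4k}=2\beta m$$
such that the blocks of each edge of $F$ have distinct colours. We will keep all of $E_0\setminus F$ and at most half of $F$.

### Step 2. Pricings and containers

Let $\Lambda=\{j\eta^2:0\le j\le\lceil\eta^{-2}\rceil\}$, so that $|\Lambda|\le\tau^{-3}$. A *pricing* is a function $\alpha:U\to\Lambda$ with $U\subseteq\mathcal B$. If all blocks of $e$ lie in $U$, write $\alpha(e)$ for the sum of their prices; an empty sum is $0$.

An edge $e\in F$ is *cheap* for $\alpha$ if all its blocks lie in $U$ and $\alpha(e)<w_e-\eta$. Let $F(\alpha)$ be the set of cheap edges.

Put $X=\mathcal B\times\Lambda$ and $n=\tau^{-2k-3}r$. Then $|X|\le n\le r/\gamma$. A pricing is determined by the set $I_\alpha=\{(B,\alpha(B)):B\in U\}\subseteq X$, so there are at most $2^{r/\gamma}$ pricings.

Define a hypergraph $\mathcal F$ on $X$ as follows. For each $e\in F$, and each assignment of prices in $\Lambda$ to its blocks with total less than $w_e-\eta$, include the corresponding set of (block, price) pairs. Call this edge of $\mathcal F$ a *copy* of $e$. In the notation of Lemma 4, $\phi(I_\alpha)=|F(\alpha)|$.

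We check the hypotheses of Lemma 4.

- The colouring splits $X$ into $k$ parts, and each copy meets each part at most once.
- There are at most $h=\tau^{-3k}m$ copies.
- By (∗), two distinct vertices of $X$ lie together in at most
$$\frac{\sigma m}r\,\tau^{-3k}=\frac{\sigma h}{r}\le\frac\sigma\gamma\cdot\frac hn\le\frac{\gamma^{k+2}}{9k}\cdot\frac hn$$
copies.

Apply the lemma with $\zeta=\tau^{2k+5}$ to obtain $\mathcal J$. Since $k\ge2$,
$$k\zeta n=k\tau^2r\le\eta r,\qquad(4/\zeta)^k\gamma h=4^k\tau^{5k^2-8k}m\le\eta^2m,$$
and
$$\ln|\mathcal J|\le4k\,\tau^{7k^2/2-2k-3}\,r\le\eta^3r. \tag{1}$$

For $J\in\mathcal J$ with $\phi(J)\le\eta^2m$, let $C_J$ be the set of edges of $F$ that have a copy inside $J$. For all other $J$, let $C_J=\emptyset$. Thus $|C_J|\le\eta^2m$ always.

**Claim 7.** Let $\alpha$ be a pricing with $|F(\alpha)|\le\gamma m$. Then some $C_J$ contains all but at most $\eta r$ edges of every matching in $F(\alpha)$.

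*Proof.* Since $\phi(I_\alpha)\le\gamma m\le\gamma h$, Lemma 4 gives $J\in\mathcal J$ with $|I_\alpha\setminus J|\le\eta r$ and $\phi(J)\le\eta^2m$. Every cheap edge has a copy inside $I_\alpha$. For the edges of a matching these copies are pairwise disjoint, so at most $\eta r$ of them meet $I_\alpha\setminus J$. ∎

Nothing defined so far depends on $\omega$.

### Step 3. A random sample

Form $N_0\subseteq F$ by including each $e\in F$ independently with probability $p/(8p_e)$. Independently, simulate an outcome $\omega$.

Let $G$ be the set of edges of $N_0$ whose own coin succeeds and whose loose vertices' coins all succeed. The coins of block vertices are ignored here. For distinct $e,e'\in F$,
$$\eta p\le p\rho^k/8\le\Pr[e\in G]\le p,\qquad\Pr[e'\in G\mid e\in G]\le p. \tag{2}$$

Set
$$b=\gamma^3D,\qquad L=\gamma^4D .$$
Since $D\ge\gamma^{-8}$, we have $b\ge\gamma^{-5}$ and $L\ge\gamma^{-4}$. Call $e\in G$ *crowded* if it contains a thin set that lies in more than $L$ edges of $G$.

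**Claim 8.** With probability at least $1-3\eta$, all of the following hold.

- **(G1)** $|N_0|\le|F|/4$.
- **(G2)** At most $br$ edges of $G$ are crowded.
- **(G3)** Every pricing $\alpha$ with $|F(\alpha)|>\gamma m$ satisfies $|G\cap F(\alpha)|>\gamma^2Dr$.

*Proof.* We show that each statement fails with probability at most $\eta$.

(G1) The mean and the variance of $|N_0|$ are at most $|F|/8$. By Chebyshev's inequality, the failure probability is at most $8/|F|\le4/(\beta D)\le\eta$.

(G2) Condition on $e\in G$, and let $S\subseteq e$ be thin. By (2), the expected number of edges of $G$ containing $S$ is at most $1+p\sigma m/r=1+\sigma D\le2\sigma D$. There are at most $k^2$ choices of $S$. So $e$ is crowded with conditional probability at most $2k^2\sigma D/L\le2k^2\gamma^4$. The expected number of crowded edges is therefore at most
$$2k^2\gamma^4pm=2k^2\gamma\,br\le\eta\,br.$$
Markov's inequality finishes this case.

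(G3) Fix $\alpha$ with $|F(\alpha)|>\gamma m$, and let $\mu=\mathbb E|G\cap F(\alpha)|$. By (2), $\mu\ge\eta\gamma Dr\ge2\gamma^2Dr$. Apply Janson's inequality, where the independent events are "$e\in N_0$ and the coin of $e$ succeeds" and "the coin of $v$ succeeds".

Two distinct edges share one of these events only if they share a loose vertex. Loose vertices are thin, so (2) gives $\bar\Delta\le\mu(1+k\sigma D)\le2k\sigma D\mu$. Hence
$$\Pr\big[|G\cap F(\alpha)|\le\gamma^2Dr\big]\le\exp\Big(-\frac{\mu}{16k\sigma D}\Big)\le\exp\Big(-\frac{\eta\gamma r}{16k\sigma}\Big)\le\exp(-r/\gamma^2).$$
A union bound over all pricings gives failure probability at most $2^{r/\gamma}\exp(-r/\gamma^2)\le\eta$. ∎

Call $(N_0,\omega)$ *good* if (G1)–(G3) hold. Let $N=N_0$ if (G1) holds, and let $N=\emptyset$ otherwise.

### Step 4. A large b-matching or a container

Take a maximum-weight matching realized in $\omega$. Delete its edges outside $E_0$, and then delete arbitrary edges until at most $r$ remain. The resulting matching $M$ satisfies
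$$f_E(\omega)-k\eta r-(\nu-r)_+\le w(M)\le r. \tag{3}$$

Obtain $G'$ from $G$ by deleting the crowded edges and the edges that have a loose vertex covered by $M$. The matching $M$ covers at most $kr$ vertices, and a loose vertex of an uncrowded edge lies in at most $L$ edges of $G$. So in the good case
$$|G\setminus G'|\le br+krL\le2br. \tag{4}$$

For $P\subseteq M\cap F$, let $U_P$ be the set of blocks of the edges of $P$. These blocks are pairwise disjoint, and $|U_P|\le kr$. Let $G_P$ be the set of edges of $G'$ all of whose blocks lie in $U_P$. Consider the fractional $b$-matching problem
$$\mathrm{LP}(P)=\max\Big\{\sum_{e\in G_P}w_ey_e\ :\ y\in[0,1]^{G_P},\ \ \sum_{e:\ B\text{ is a block of }e}y_e\le b\ \text{ for all }B\in U_P\Big\}.$$
Call $P$ *replaceable* if $\mathrm{LP}(P)\ge b\,(w(P)-4\eta r)$.

**Claim 9.** If $P$ is replaceable, then $G$ contains a realized matching of weight at least $w(P)-6\eta r$ that is vertex-disjoint from $M\setminus P$.

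*Proof.* An optimal extreme point $y$ has at most $|U_P|\le kr\le\eta br$ fractional coordinates. Hence $Y=\{e:y_e=1\}$ has weight at least $b(w(P)-5\eta r)$.

Form an auxiliary hypergraph by replacing each $e\in Y$ with the set of its blocks and its loose vertices, treating each block as a single vertex. Pad each such set to size $k+1$ with new private vertices. Every set receives at least one private vertex, so there are no repeated edges.

In this hypergraph, each block has degree at most $b$. No edge of $Y$ is crowded, so by (∗) each loose vertex has degree at most $L$, and any two blocks lie together in at most $L$ edges. Thus all degrees are at most $b$, and any two vertices lie together in at most $L=\gamma b$ edges.

Both $b$ and $L$ are powers of $1/\eta$ with positive exponents depending only on $k$ and $s$. So $L=b^\delta$, where $\delta\in(0,1)$ is one of at most $2k$ values depending only on $k$. By the Molloy–Reed theorem, the auxiliary hypergraph splits into at most
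$$b\big(1+\gamma^{1/(k+1)}\ln^5b\big)\le(1+\eta)b$$
matchings. Here we used $\gamma^{1/(k+1)}\le\eta^2$ and $\ln b\le a\ln(1/\eta)$. Since $w(P)\le r$, the heaviest of these matchings has weight at least
$$\frac{w(P)-5\eta r}{1+\eta}\ge w(P)-6\eta r .$$

It remains to check the corresponding original edges.

- They are pairwise disjoint, because the blocks in $U_P$ are disjoint and contain no loose vertices.
- They avoid $M\setminus P$, because their block vertices are covered by $P$ and their loose vertices are not covered by $M$.
- They are realized, because they belong to $G$ and their block vertices lie in realized edges of $P$. ∎

**Claim 10.** If $P$ is not replaceable, then an optimal dual solution yields a pricing $\alpha$ with $|P\cap F(\alpha)|\ge2\eta r$. In the good case, this pricing also satisfies $|F(\alpha)|\le\gamma m$.

*Proof.* By duality there is $\alpha':U_P\to[0,\infty)$ with
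$$b\sum_{B\in U_P}\alpha'(B)+\sum_{e\in G_P}\big(w_e-\alpha'(e)\big)_+=\mathrm{LP}(P)<b\,(w(P)-4\eta r).$$
As weights are at most $1$, we may assume $\alpha'\le1$. Round each value up to $\Lambda$ to obtain a pricing $\alpha$ on $U_P$. The total price rises by at most $k\eta^2r\le\eta r$, so
$$\sum_{B\in U_P}\alpha(B)\le w(P)-3\eta r,\qquad\sum_{e\in G_P}\big(w_e-\alpha(e)\big)_+\le br. \tag{5}$$

Each block in $U_P$ belongs to exactly one edge of $P$. The first inequality in (5) therefore says that $\sum_{e\in P}(w_e-\alpha(e))\ge3\eta r$. The edges that are not cheap contribute at most $\eta r$ in total, and each cheap edge contributes at most $1$. So at least $2\eta r$ edges of $P$ are cheap.

Every cheap edge of $G'$ lies in $G_P$ and contributes more than $\eta$ to the second sum in (5). In the good case, (4) now gives
$$|G\cap F(\alpha)|\le br/\eta+2br\le3\gamma^3Dr/\eta\le\gamma^2Dr .$$
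By (G3), $|F(\alpha)|\le\gamma m$. ∎

### Step 5. The output

Let $J_0$ be the member of $\mathcal J$ obtained by taking every $T_i$ empty in Lemma 4. Start with $P=M\cap F$ and $C=C_{J_0}$. While $P$ is not replaceable, do the following.

1. Compute $\alpha$ as in Claim 10. If $|F(\alpha)|>\gamma m$, abort the loop.
2. Take $C_J$ from Claim 7. Replace $C$ by $C\cup C_J$ and $P$ by $P\setminus C_J$.

When the loop ends or aborts, output
$$E'=(E_0\setminus F)\cup N\cup C .$$

**Size.** By Claims 7 and 10, each completed pass removes at least $\eta r$ edges from $P$. So there are at most $t=\lfloor1/\eta\rfloor$ completed passes, and
$$|C|\le(t+1)\eta^2m\le2\eta m\le|F|/4.$$
Also $|N|\le|F|/4$. Hence $|E'|\le m-|F|/2\le(1-\beta)m$.

**Value on the simulated outcome.** In the good case the loop does not abort, so the final $P$ is replaceable. Moreover, $M\setminus P\subseteq E'$ and $G\subseteq N\subseteq E'$. Claim 9 gives $f_{E'}(\omega)\ge w(M)-6\eta r$. The bad case has probability at most $3\eta$, and $w(M)\le r$ always. By (3),
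$$\mathbb Ef_{E'}(\omega)\ge\mathbb Ew(M)-9\eta r\ge\operatorname{opt}(E)-\mathbb E(\nu-r)_+-(k+9)\eta r. \tag{6}$$

**Value on a fresh outcome.** Condition on $N_0$, which is independent of $\omega$. The set $C$ has the form $C_{J_0}\cup C_{J_1}\cup\dots\cup C_{J_t}$, where we repeat $J_0$ if there were fewer than $t$ passes. Thus $E'$ belongs to a family $\mathcal Q$ that does not depend on $\omega$. By (1),
$$\ln|\mathcal Q|\le t\ln|\mathcal J|\le\eta^2r .$$
Applying Lemma 5 and averaging over $N_0$ gives
$$\mathbb E\operatorname{opt}(E')\ge\mathbb Ef_{E'}(\omega)-(k+2)\eta r .$$
Together with (6), this proves Proposition 6. ∎

## 5. Proof of Theorem 1

### Iterating the reduction

**Proposition 11.** Let $\varepsilon\in(0,1/2]$, and suppose the ratio of any two weights is at most $W$. There is a random $Q\subseteq E$ with $\mathbb E\operatorname{opt}(Q)\ge(1-\varepsilon)\operatorname{opt}(E)$ that always satisfies
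$$w(Q)\le\Big(\frac W{\varepsilon\rho}\Big)^{O_k(1)}\,\frac{\operatorname{opt}(E)}p .$$

*Proof.* Scale the weights into $[1/W,1]$, and take $\lambda$ from Lemma 3. Then
$$\operatorname{opt}(E)\ge\frac{\rho^k\lambda}{8kW}. \tag{7}$$
If $\lambda\le1$, then $|E|\le\lambda/p$, and $Q=E$ works.

Otherwise put $R=(k+1)\lambda$. By Lemma 3, every sub-instance satisfies $\mathbb E\nu\le R$ and $\mathbb E\nu^2\le2R^2$. Let $\xi_0$ be the largest power of $1/2$ not exceeding $c_1\varepsilon\rho^k/W$, where $c_1>0$ is sufficiently small in terms of $k$.

While the current number $m$ of edges is at least $R\xi_0^{-2a-2}/p$, let $\xi\le\xi_0$ be the smallest power of $1/2$ with $m\ge R\xi^{-2a-2}/p$. Apply Proposition 6 to the current edge set, with fresh randomness and with
$$\eta=\xi^2,\qquad r=\lceil R/\xi\rceil\le2R/\xi .$$
Its hypotheses hold, because $\eta\le\eta_0\rho^k$, $r\ge R$, and $\eta^{-a}r/p\le2R\xi^{-2a-1}/p\le m$.

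Using $(x-r)_+\le x^2/(4r)$, the conditional expected loss in this step is at most
$$\frac{2R^2}{4r}+(2k+11)\xi^2r\le(4k+23)\,\xi R .$$
Each step multiplies $m$ by at most $1-\beta$, so each value of $\xi$ is used $O_k(1)$ times. On every run, the values of $\xi$ therefore sum to $O_k(\xi_0)$. The total expected loss is $O_k(\xi_0R)$, which is at most $\varepsilon\operatorname{opt}(E)$ by (7) and the choice of $c_1$.

The final set satisfies $w(Q)\le|Q|<R\xi_0^{-2a-2}/p$. Combining this with (7) gives the weight bound. ∎

### Arbitrary weights

Put $z=1+k/\varepsilon$ and $\ell=\lceil1/\varepsilon\rceil$. Choose $j\in\{0,\dots,\ell-1\}$ uniformly at random. For each integer $i$, let
$$E^{(i)}=\{e\in E:\ j+i\ell<\lfloor\log_zw_e\rfloor<j+(i+1)\ell\}.$$
Each edge is left out of all these groups with probability $1/\ell\le\varepsilon$. Splitting an optimal realized matching among the groups gives
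$$\mathbb E_j\sum_i\operatorname{opt}(E^{(i)})\ge(1-\varepsilon)\operatorname{opt}(E). \tag{8}$$

Within a group, the ratio of any two weights is at most $z^\ell=\varepsilon^{-O_k(1/\varepsilon)}$. For $t\ge1$, every edge of $E^{(i+t)}$ is at least $z^t$ times as heavy as every edge of $E^{(i)}$.

Take one matching in each group, and delete from their union every edge that meets an edge of the union from a heavier group. What remains is a matching. An edge $e$ causes at most $k$ deletions in each lighter group, of total weight at most $kw_e\sum_{t\ge1}z^{-t}=\varepsilon w_e$. Hence, for any sets $Q^{(i)}\subseteq E^{(i)}$,
$$\operatorname{opt}\Big(\bigcup_iQ^{(i)}\Big)\ge(1-\varepsilon)\sum_i\operatorname{opt}(Q^{(i)}). \tag{9}$$
In particular, $\sum_i\operatorname{opt}(E^{(i)})\le2\operatorname{opt}(E)$.

If $W\le\varepsilon^{-1/\varepsilon}$, apply Proposition 11 directly to $E$. Otherwise apply it to each nonempty group and take the union. By (8) and (9), in either case we obtain a random $Q$ with
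$$\mathbb E\operatorname{opt}(Q)\ge(1-3\varepsilon)\operatorname{opt}(E),\qquad w(Q)\le\frac{K}{p}\operatorname{opt}(E),$$
where $K=\big(\min\{W,\varepsilon^{-1/\varepsilon}\}/(\varepsilon\rho)\big)^{O_k(1)}$.

### Bounding the maximum degree

Let $\Delta=\lceil kK/(\varepsilon p)\rceil$, and let $Q_v$ be the set of edges of $Q$ containing $v$. At each vertex $v$, mark all but the $\Delta$ heaviest edges of $Q_v$. Delete every edge that is marked at some vertex. The remaining set has maximum degree at most $\Delta$.

An edge marked at $v$ has weight at most $w(Q_v)/\Delta$, and a matching has at most one edge at $v$. So every matching in $Q$ loses weight at most
$$\sum_v\frac{w(Q_v)}\Delta\le\frac{k\,w(Q)}\Delta\le\varepsilon\operatorname{opt}(E).$$
The expected value of the remaining set is therefore at least $(1-4\varepsilon)\operatorname{opt}(E)$. Running the construction with $\varepsilon/4$ gives the randomized guarantee. The degree bound holds on every run, so some run gives the fixed set asserted in the theorem.

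### Running time

Fix $k$ and assume the input is rational. There are at most $|E|$ nonempty groups, and each uses $O_k(\log|E|)$ applications of Proposition 6.

In one application, $1/\eta\le D\le m$, and $\mathcal F$ has at most $\tau^{-3k}m\le Dm\le m^2$ edges. The colouring in Step 1 can be found by the method of conditional expectations. The procedure makes one oracle call to compute $M$, solves at most $1+1/\eta$ linear programs, and runs the sampling procedure of Lemma 4 at most $1/\eta$ times. It never needs to test (G2) or (G3), or to carry out the rounding in Claim 9. The expected running time is therefore polynomial. This completes the proof of Theorem 1. ∎

## References

1. S. Assadi, S. Khanna, Y. Li. The stochastic matching problem with (very) few queries. EC 2016.
2. S. Assadi, S. Khanna, Y. Li. The stochastic matching problem: Beating half with a non-adaptive algorithm. EC 2017.
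3. J. Balogh, R. Morris, W. Samotij. Independent sets in hypergraphs. *J. Amer. Math. Soc.* 28 (2015).
4. S. Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367, 2026.
5. S. Behnezhad, M. Derakhshan. Stochastic weighted matching: (1−ε) approximation. FOCS 2020.
6. S. Behnezhad, M. Derakhshan, M. Hajiaghayi. Stochastic matching with few queries: (1−ε) approximation. STOC 2020. arXiv:2002.11880.
7. A. Blum, J. P. Dickerson, N. Haghtalab, A. D. Procaccia, T. Sandholm, A. Sharma. Ignorance is almost bliss: Near-optimal stochastic matching with few queries. EC 2015. arXiv:1407.4094.
8. S. Boucheron, G. Lugosi, P. Massart. On concentration of self-bounding functions. *Electron. J. Probab.* 14 (2009), 1884–1899.
9. J. van den Brand, I. L. Gørtz, C. Pabbaraju, D. Panigrahi, C. Stein, M. Stouras, O. Svensson, A. Vakilian. An optimal algorithm for stochastic vertex cover. STOC 2026. arXiv:2603.27795.
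10. M. Derakhshan, M. Saneian. Query efficient weighted stochastic matching. ICALP 2025.
11. S. Dughmi, Y. H. Kalayci, N. Patel. On sparsification of stochastic packing problems. ICALP 2023. arXiv:2211.07829.
12. A. Farhadi, J. Gilbert, M. Hajiaghayi. Generalized stochastic matching. AAAI 2022. arXiv:2205.14717.
13. M. Gupta, R. Peng. Fully dynamic (1+ε)-approximate matchings. FOCS 2013.
14. S. Janson, T. Łuczak, A. Ruciński. *Random Graphs.* Wiley, 2000.
15. T. Maehara, Y. Yamaguchi. Stochastic packing integer programs with few queries. SODA 2018. arXiv:1707.04020.
16. M. Molloy, B. Reed. Near-optimal list colorings. *Random Structures Algorithms* 17 (2000).
17. D. Saxton, A. Thomason. Hypergraph containers. *Invent. Math.* 201 (2015).
18. S. Ehard, S. Glock, F. Joos. Pseudorandom hypergraph matchings. arXiv:1907.09946.
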